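\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
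\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fsl}{\mathfrak{sl}_2}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\title{Nonlinear differential equations satisfied by integral $q$-series:\\
a converse to Ramanujan's system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A converse is proved to the classical fact that modular forms satisfy nonlinear differential equations. Let $f$ be a power series in $q$, not a rational function, whose coefficients are integers of polynomial growth. Suppose that $f$ satisfies an autonomous algebraic differential equation, of any order, whose linearization has maximally unipotent monodromy at $q=0$. It is shown that $f$ is then algebraic over the field generated by the Eisenstein series $E_2,E_4,E_6$. The local condition is also necessary. No functional equation, Fuchsian group, or symmetry of the differential equation is assumed. Up to an algebraic change of variables, Ramanujan's system is therefore the only one of its kind. For equations with this local behavior, a question of Zudilin and Fonseca on the scope of Nesterenko's transcendence method is answered.
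\end{abstract}

\section{General introduction}

In this article we show that the modularity of a $q$-series can be deduced from a nonlinear ordinary differential equation (ODE) that it satisfies. The classical examples are Jacobi's equation for the theta-nulls, Ramanujan's system for $E_2,E_4,E_6$, and the generalized Chazy equations that Maier \cite{Maier} attached to $\Gamma_0(N)$, $N=2,3,4$, and to the other arithmetic triangle groups with a cusp. They share two quite different features.
\begin{enumerate}
\item The first is arithmetic. Each has a solution which, suitably normalized, is a power series in $q=e^{2\pi i\tau}$ with integer coefficients of polynomial growth.
\item The second is geometric. Each has order three and is invariant under M\"obius transformations of $\tau$, and its special solution is automorphic for a group commensurable with $\Gamma(1)=PSL(2,\Z)$.
\end{enumerate}
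The aim of \cite{Maier} is to find out which nonlinear ODEs come from modular forms. We ask whether the first feature forces the second.

The question comes from transcendence theory. Nesterenko's proof \cite{Nes} that $\pi,e^\pi,\Gamma(1/4)$ are algebraically independent uses only Ramanujan's system, the first feature, and a multiplicity estimate. Zudilin \cite{Zud} asked whether these properties are shared by any functions unrelated to modular forms. Fonseca \cite[\S1]{Fon} extended the method to integral curves of algebraic vector fields and made the question precise. He observed that a proof that there are no other examples would be as remarkable as a new example.

The earlier results that we know of on integrality and modularity begin with a group. Calegari, Dimitrov and Tang \cite{CDT} proved that a modular form with integer coefficients on a finite-index subgroup of $\Gamma(1)$ is a congruence form. Doran, Gannon, Movasati and Shokri \cite{DGMS} showed, using Darboux--Halphen systems, that among triangle groups with a cusp only the arithmetic ones have an algebra of automorphic forms defined over $\Z$. Casale, Freitag and Nagloo \cite{CFN} tied the arithmeticity of a Fuchsian group to algebraic relations among solutions of its Schwarzian equation. In each case the $SL(2)$ symmetry is part of the data. Here the ODE may have any order and any form, and the symmetry has to be constructed.

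Our main result, Theorem~\ref{thm:main}, answers the question for every equation whose linearization has maximally unipotent monodromy at $q=0$. This is a condition on formal solutions, and it holds in all the classical examples. We do not settle the question without it; see \S\ref{sec:discussion}.

\section{Motivation and the main theorem}\label{sec:main}

Write $\theta=q\,d/dq=(2\pi i)^{-1}d/d\tau$ and $L=\log q$, and let $\HH$ be the upper half plane. Ramanujan's system is
\begin{equation}\label{eq:ram}
\theta E_2=\tfrac1{12}(E_2^2-E_4),\qquad
\theta E_4=\tfrac13(E_2E_4-E_6),\qquad
\theta E_6=\tfrac12(E_2E_6-E_4^2).
\end{equation}
The three series are algebraically independent \cite{Mah}. So on $\cM=\C(E_2,E_4,E_6)$ one can define derivations $\partial=12\,\partial/\partial E_2$ and $W$, where $WE_k=\frac k2E_k$. They satisfy $[\partial,\theta]=2W$ and $[W,\theta]=\theta$. Hence
\[
\delta=\partial+2LW+L^2\theta
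\]
commutes with $\theta$.

Let $f\in\C[[q]]$ be nonconstant and algebraic over $\cM$. Then $\delta f$ solves the linearization of the minimal autonomous equation of $f$. It is quadratic in $L$, so together with its two $L$-derivatives it gives three independent solutions. The minimal equation therefore has order exactly $3$, and the monodromy of its linearization is a single unipotent Jordan block.

\begin{definition}\label{def:mum}
Let $f\in\C[[q]]$ satisfy $Q(f,\theta f,\dots,\theta^nf)=0$, where $Q\in\C[X_0,\dots,X_n]$ and $n\ge1$. Let $Q_i$ be the value of $\partial Q/\partial X_i$ at $f$. The equation is \emph{maximally unipotent at $f$} if $Q_n\neq0$ and the linearized equation
\[
Q_n\theta^nv+\dots+Q_1\theta v+Q_0v=0
\]
has a solution $v\in\C((q))[L]$ of degree $n-1$ in $L$.
\end{definition}

\begin{definition}
A series $\sum a_nq^n\in\Z[[q]]$ has \emph{slow growth} if $\log(1+|a_n|)=O(n^\epsilon)$ for every $\epsilon>0$. This holds if the $a_n$ are polynomially bounded.
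\end{definition}

\begin{theorem}\label{thm:main}
Let $f\in\Z[[q]]$ have slow growth, and suppose that $f$ is not a rational function. The following are equivalent.
\begin{enumerate}
\item $f$ satisfies an autonomous algebraic differential equation, of some order, that is maximally unipotent at $f$.
\item $f$ is algebraic over $\Q(E_2,E_4,E_6)$.
\end{enumerate}
When they hold, the minimal equation of $f$ has order $3$, and the fields $\Q(f,\theta f,\theta^2f)$ and $\Q(E_2,E_4,E_6)$ have the same algebraic closure.
\end{theorem}

\begin{corollary}\label{cor:system}
Let $y_1,\dots,y_n\in\Z[[q]]$ have slow growth, not all of them being rational functions. Suppose that they satisfy an autonomous system $\theta y=V(y)$, with $V$ rational, and that the variational system $\theta v=V'(y)v$ has a solution in $\C((q))[L]^n$ of degree $n-1$ in $L$. Then $\Q(y_1,\dots,y_n)$ and $\Q(E_2,E_4,E_6)$ have the same algebraic closure. If the $y_i$ are algebraically independent, then $n=3$ and the system is obtained from \eqref{eq:ram} by an algebraic change of variables.
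\end{corollary}

\begin{remark}
Let $u$ be a nonconstant solution of a generalized Chazy equation $p(u_4,u_6,u_8)=0$, in the sense of \cite{Maier}, on which $\partial p/\partial u_8$ does not vanish identically. By M\"obius invariance, $\tau^2\dot u+2\tau u+1$ solves the linearized equation. So for these equations Definition~\ref{def:mum} is automatically satisfied.
\end{remark}

\begin{remark}
Some growth condition is needed. The series $E_4(2q)$ has integer coefficients and satisfies the same equation as $E_4(q)$. It is not algebraic over $\cM$, since its natural boundary is $|q|=\frac12$.
\end{remark}

The implication $(2)\Rightarrow(1)$ was proved above. The rest of the article proves the converse, as follows. In \S\ref{sec:twist} we show, working at one prime, that $f(\zeta q)$ is algebraic over the differential field of $f$ for each root of unity $\zeta$. In \S\ref{sec:log} we deduce that the formal solutions of all the higher variational equations have small height. A sieve over many primes then shows that the logarithm of the local monodromy is algebraic, up to at most one new transcendental function. In \S\ref{sec:lie} this produces the Lie algebra $\fsl$. In \S\ref{sec:proof} we obtain in turn an algebraic curve, a Schwarzian equation, a Fuchsian lattice, and its arithmeticity. The Appendix contains a multiplicity estimate.

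The pairing of auxiliary polynomials with multiplicity estimates follows \cite{Nes}. The balancing of $p$-adic against archimedean estimates is in the tradition of arithmetic algebraization \cite{Bost,CDT}. The curves modulo $p$ in \S\ref{sec:sieve} are modeled on the one that Swinnerton-Dyer \cite{SD} found for $E_2,E_4,E_6$; see also \cite{Bia}. The Lie algebra of \S\ref{sec:lie} is an elementary substitute for the Malgrange pseudogroup \cite{Mal}.

\section{Unipotent modules and twisting identities}\label{sec:twist}

\subsection{Notation}

Let $\cP$ be the field of complex Puiseux series in $q$. A bar over a subfield denotes its algebraic closure in $\cP$, and $\C\langle t\rangle$ denotes $\C(t,\theta t,\theta^2t,\dots)$. For $s\in\Q$, the \emph{twist} $T_s$ is the automorphism $q^a\mapsto e^{2\pi isa}q^a$ of $\cP$, i.e., $\tau\mapsto\tau+s$. The twists commute with $\theta$, and their common fixed field is $\C$.

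Let $(\cE,\nabla)$ be a finite-dimensional differential module over $\cP$, $\C((q))$ or $\Q((q))$. Put $\cE^0=\bigcup_n\ker\nabla^n$. We call $\cE$ \emph{unipotent} if $\cE^0$ spans it; equivalently, if it has a full set of solutions that are polynomials in $L$. A basis of $\cE^0$ over the constants is then a basis of $\cE$. We write $N$ for the linear endomorphism of $\cE$ that agrees with $\nabla$ on $\cE^0$. Up to a constant factor, $N$ is the logarithm of the local monodromy.

The following facts are standard. Unipotent modules are closed under subquotients, duals, tensor products and extensions, and $\cE\mapsto\cE^0$ is exact and respects these operations. Unipotence descends from $\C((q))$ to $\Q((q))$. A unipotent scalar equation is Fuchsian at $q=0$.

We call $\cE$ a \emph{single block} if it is unipotent and $N$ has only one Jordan block. Its submodules then form a chain, and its nonzero subquotients are single blocks. For modules over a smaller field, all these terms refer to the extension of scalars.

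If $\cF$ is a $\theta$-stable field of finite transcendence degree, its module of differentials $\Omega_\cF$ is a differential module, with $\nabla(a\,db)=\theta a\,db+a\,d(\theta b)$. Contraction with $\theta$ is a morphism $\iota$ from it to the trivial module.

\begin{lemma}\label{lem:simple}
Let $\cF\supset\C$ be such a field, with $\Omega_\cF$ a single block. If $t\in\overline{\cF}$ is nonconstant, then $\overline{\C\langle t\rangle}=\overline{\cF}$.
\end{lemma}

\begin{proof}
The kernel of $\iota$ is the unique maximal submodule of $\cP\otimes\Omega_\cF$. The submodule $\cP\otimes\Omega_{\C\langle t\rangle}$ is not contained in it, so it is the whole module.
\end{proof}

In the situation of Corollary~\ref{cor:system}, $\Omega_{\C(y)}$ is a quotient of the module of the variational system, and so is a single block. By Lemma~\ref{lem:simple}, any $y_i$ that is not rational satisfies condition (1) of the theorem and generates the same algebraic closure. Thus the corollary follows from the theorem.

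\emph{From now on, $f$ satisfies the hypotheses of Theorem~\ref{thm:main} and its condition (1).} Put
\[
x_i=\theta^if,\qquad F=\Q(x_0,x_1,\dots),\qquad \cK=\overline{\C F},
\]
and let $d\ge1$ be the transcendence degree of $F$. The series $x=(x_0,\dots,x_{d-1})$ are algebraically independent, over $\C$ as well as over $\Q$. They satisfy an irreducible relation $P(x_0,\dots,x_d)=0$ with integer coefficients. Let $\Delta\ne0$ be the value of $\partial P/\partial X_d$. By induction, $x_j$ is $\Delta^{-2j}$ times an integer polynomial of degree $O(j+1)$ in $x_0,\dots,x_d$.

The module $\Omega_F$ is generated by $df$, which is killed by $\sum Q_i\nabla^i$. So $\Omega_F$ is a single block, over $\C((q))$ and over $\Q((q))$. In particular the linearization of $P$ is Fuchsian, and the multiplicity estimate of the Appendix applies to the elements of $F$.

Below, $C$ denotes constants that depend only on $f$ and on the integer $k$ of \S\ref{sec:log}. The height of a polynomial is the largest absolute value of its coefficients.

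\subsection{The twists are algebraic}

\begin{proposition}\label{prop:twist}
Let $\ell$ be a prime power and let $0\le i<d$. There is a nonzero polynomial $\Phi\in\Z[X_0,\dots,X_{d-1},Y]$, of degree at most $\ell^C$ and height at most $\exp(\ell^C)$, such that
\[
\Phi\bigl(x(q),\,x_i(\zeta q)\bigr)=0
\]
for every root of unity $\zeta$ of order $\ell$. Consequently $\cK$ is stable under all twists.
\end{proposition}

\begin{proof}
By Galois conjugation it suffices to treat one $\zeta$. Let $\ell$ be a power of $p$, and put $y=x_i(\zeta q)$.

Let $W_R$ be the $\Q$-span of the products $x_{j_1}\cdots x_{j_m}$ with $\sum(1+j_a)\le R$. The elements of $\Delta^{2R}W_R$ are polynomials of degree $O(R)$ on the hypersurface $P=0$. Hence $\Lambda_R=W_R\cap\Z[[q]]$ is a free abelian group of rank at most $CR^d$.

In $\Z_p[\zeta][[q]]$ one has
\[
y=\sum_{j\ge0}(\zeta-1)^j\binom{\theta}{j}x_i,\qquad \binom{\theta}{j}x_i\in\Lambda_{j+d},
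\]
and $p$ divides $(\zeta-1)^\ell$. Let $D$ be a large integer, and put $n=\lceil D^{1+1/(2d+2)}\rceil$. Each monomial in $x,y$ of degree less than $D$ in each variable is then congruent modulo $p^n$ to an element of $\Z[\zeta]\Lambda_{Cn\ell}$. So integer combinations of these monomials take at most $\exp(C\ell^{d+2}n^{d+1})$ values modulo $p^n$.

There are at least $\exp(D^{d+2})$ such combinations with coefficients in $[0,e^D]$, while $n^{d+1}\le CD^{d+3/2}$. Take $D=\lceil C\ell^{2d+4}\rceil$. By the box principle there is a nonzero $\Phi$, of height at most $e^D$, with
\[
\Phi(x,y)\in p^n\Z[\zeta][[q]].
\]

Suppose that $\Phi(x,y)\neq0$. By Proposition~\ref{prop:mult} its order is at most $D^C$, uniformly in $\zeta$. By slow growth, all conjugates of its leading coefficient are at most $\exp(D^{1+o(1)})$ in absolute value. For large $D$ this is less than $p^n$, a contradiction.

Thus $T_s\cK\subset\cK$ when $s$ has prime power denominator, and such numbers generate $\Q$.
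\end{proof}

Consider a unipotent module over $\cP$ on which the twists act semilinearly and commute with $\nabla$, each vector being fixed by $T_n$ for some integer $n\ne0$. Every twist then acts on $\cE^0$ with finite order. We call the module \emph{good} if the twists act trivially on $\cE^0$. In that case $\cE^0$ is the space of all twist-invariant vectors. A unipotent matrix of finite order is the identity, so good modules are closed under extensions. They are also closed under duals, tensor products and twist-stable subquotients.

The module $\Omega_\cK$ is good. Indeed, a twist commutes with a single Jordan block and has finite order, so it is a scalar on $\Omega_\cK^0$. The scalar is $1$ because $\iota$ is equivariant and nonzero.

\section{The logarithm of the monodromy}\label{sec:log}

For $k\ge1$ let $\cD_k$ be the $F$-vector space of differential operators $F\to F$ of order at most $k$, with $\nabla D=\theta D-D\theta$. Then $\cP\otimes\cD_k$ is the space of $\C$-linear differential operators $\cK\to\cP$ of order at most $k$, and the twists act on it by conjugation. Its graded pieces are symmetric powers of the dual of $\Omega_\cK$. So it is good, and it is unipotent over $\Q((q))$.

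We use the basis $\partial_x^\alpha$, $|\alpha|\le k$, of size $r$. Let $S\in GL_r(\Q((q)))$ be a matrix whose columns form a basis of $\cD_k^0$. Then
\begin{equation}\label{eq:S}
\nabla=S(\theta+N_0)S^{-1},\qquad N_k=SN_0S^{-1},
\end{equation}
where $N_0$ is a constant nilpotent matrix with rational entries, and $N_k$ is the matrix of $N$. The goal of this section is

\begin{proposition}\label{prop:one}
The entries of all the matrices $N_k$ generate an extension of $F$ of transcendence degree at most $1$.
\end{proposition}

\subsection{Heights}

Call $u\in\Q[[q]]$ \emph{small} if for each $M$ there are $a,b\in\Z[q]$, of height at most $\exp(M^{o(1)})$, such that
\[
b(0)\neq0,\qquad bu\equiv a\pmod{q^M}.
\]
Call a Laurent series small if it is a power of $q$ times a small power series. The small Laurent series form a field, which contains $q$ and $F$. If $p\nmid b(0)$, then the first $M$ coefficients of $u$ are $p$-integral.

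\begin{lemma}\label{lem:small}
The entries of $S$ are small.
\end{lemma}

\begin{proof}
Choose a matrix $G$ over $\Q[q,q^{-1}]$ with $\tilde S=GS\equiv1\pmod q$, and put
\[
B_c(q)=\tilde S(cq)\tilde S(q)^{-1},\qquad\text{so that}\qquad B_{cc'}(q)=B_c(c'q)B_{c'}(q).
\]
Let $M$ be large and even. For an $r\times r$ matrix $B$ of power series, let $[B]$ be the $rM\times rM$ matrix by which it acts modulo $q^M$.

\emph{Roots of unity of prime order.} Let $\zeta$ have prime order $p\le C\log M$, and put $y_i=x_i(\zeta q)$. The operators in $\cD_k^0$ are twist-invariant. So $S(\zeta q)S(q)^{-1}$ is the matrix that expresses the $\partial_x^\alpha$ in terms of the $\partial_y^\beta$. By the chain rule, its entries are fixed polynomials in the partial derivatives of the $y_i$ with respect to $x$.

Replace each $\Phi$ of Proposition~\ref{prop:twist} by a suitable $Y$-derivative, so that $\Phi_Y(x,y_i)\neq0$, and differentiate implicitly. This writes $B_\zeta$ as a quotient of a matrix by a nonzero scalar, both being polynomials in $q,x,y$ over $\Z[\zeta]$, of degree at most $p^C$ and height at most $\exp(p^C)$.

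Multiply the scalar by its Galois conjugates, and divide by the leading power of $q$. The exponent of this power is at most $p^C$, by Proposition~\ref{prop:mult}. One obtains
\[
B_\zeta=A_\zeta/\delta_p,\qquad \delta_p\in\Z[[q]],\quad \delta_p(0)\ne0,
\]
where $A_\zeta$ has entries in $\Z[\zeta][[q]]$ and $\delta_p$ does not depend on $\zeta$. The first $M$ coefficients of $A_\zeta$ and $\delta_p$ are at most $\exp(M^{o(1)})$ in absolute value.

Each minor of $[B_\zeta]$, multiplied by $\delta_p(0)^{rM}$, is up to sign a maximal minor of the matrix $\bigl([\delta_p]\ [A_\zeta]\bigr)$. It is therefore an algebraic integer of absolute value at most $\exp(M^{1+o(1)})$. Replacing $q$ by $\zeta'q$, with $\zeta'$ a root of unity, multiplies the minors by roots of unity.

\emph{Averaging.} Let $n$ be the product of the primes $p\le C\log M$, with $C$ so large that $n\ge rM^2$. Put $m=\prod_{p\mid n}\delta_p(0)^{rM}$. Each $n$th root of unity $c$ is a product of $O(\log M)$ roots of distinct prime orders. By the Cauchy--Binet formula, $m$ times any minor of $[B_c]$ is an algebraic integer of absolute value at most $\exp(M^{1+o(1)})$.

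Now regard $c$ as a variable. Each minor of $[B_c]$ is a polynomial in $c$ of degree less than $rM^2$. Its value at $c=0$ is the corresponding minor of $[\tilde S^{-1}]$, and this value is its average over the $n$th roots of unity. Hence $nm$ times any minor of $[\tilde S^{-1}]$ is a rational integer of absolute value at most $\exp(M^{1+o(1)})$.

\emph{Conclusion.} Let $u$ be an entry of $\tilde S^{-1}$. The pairs $(a,b)$ of integer polynomials with $\deg a<M$, $\deg b<M/2$ and $a\equiv ub\pmod{q^M}$ form a primitive lattice of rank $M/2$. Its Pl\"ucker coordinates are proportional to certain minors of $[\tilde S^{-1}]$, the empty minor $1$ among them. So its covolume is at most $\exp(M^{1+o(1)})$.

By Minkowski's theorem the lattice contains a nonzero pair of height at most $\exp(M^{o(1)})$, and necessarily $b\neq0$. Dividing by $q^{\ord b}$ gives the required approximation modulo $q^{M/2}$. Thus the entries of $\tilde S^{-1}$ are small, and so are those of $S$.
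\end{proof}

Since $\Omega_F$ is dual to $\cD_1/\cD_0$, the same holds for the corresponding matrix $S$ of $\Omega_F$, in the basis $dx_0,\dots,dx_{d-1}$.

\subsection{A sieve on $p$-curvatures}\label{sec:sieve}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
The field generated by the entries of $N_k$ increases with $k$. So suppose that two entries $u_1,u_2$ of one $N_k$ are algebraically independent over $F$. They are small. They satisfy unipotent linear equations over $F$, since $N_k$ is a horizontal endomorphism. So Proposition~\ref{prop:mult} applies to $x,u_1,u_2$.

Let $D$ be large, put $X=D^{1+1/(2d+2)}$, and let $M$ be a sufficiently large fixed power of $D$. Let $e$ bound the orders of the poles of $S^{\pm1}$ for the two modules $\cD_k$ and $\Omega_F$. Apply the definition of smallness, with precision $M+2e$, to the entries of $q^eS^{\pm1}$ and to $q^{2e}u_1,q^{2e}u_2$. We may use a common denominator $b$.

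Call a prime $p\le X$ \emph{admissible} if it does not divide $b(0)$ and exceeds a constant depending only on $f$ and $k$. As $|b(0)|\le\exp(D^{o(1)})$, the product of the admissible primes exceeds $e^{X/2}$.

\emph{The $p$-curvature} (cf.\ \cite{Katz}). For either module, let $\Gamma_n$ be the matrix whose columns are the images of the basis vectors under $\nabla^n$. Its entries are $\Delta^{-Cn}$ times integer polynomials of degree at most $Cn$ in $x_0,\dots,x_d$. By \eqref{eq:S},
\[
\Gamma_p-\Gamma_1=S\bigl((\theta+N_0)^p-(\theta+N_0)\bigr)S^{-1}.
\]
For each integer $m$ one has $(m+N_0)^p\equiv m\pmod p$. So for admissible $p$,
\begin{equation}\label{eq:pcurv}
\Gamma_1-\Gamma_p\equiv N \pmod{(p,\,q^M)}.
\end{equation}

\emph{A curve modulo $p$.} Let $\bar x\in\F_p[[q]]^{d+1}$ be the reduction of $(x_0,\dots,x_d)$. It is nonconstant, and $\Delta$ does not vanish at it. Since $\theta^p=\theta$ on $\F_p((q))$, it satisfies the equations
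\[
P=0,\qquad \theta^px_i-\theta x_i=0\quad(0\le i<d).
\]
After clearing powers of $\Delta$, the last $d$ equations have degree at most $Cp$. Their Jacobian matrix on the hypersurface $P=0$ is the matrix $\Gamma_p-\Gamma_1$ of $\Omega_F$.

As $\Omega_F$ is a single block, some fixed minor of order $d-1$ of its matrix $N$ is nonzero. By \eqref{eq:pcurv} the Jacobian has rank at least $d-1$ at $\bar x$. So the Zariski closure $Z_p$ of $\bar x$ is an integral curve, and it is a component of the intersection of $P=0$ with $d-1$ of the other equations. By B\'ezout's inequality, $\deg Z_p\le Cp^{d-1}$. Hence the polynomials of degree at most $R$ in $\bar x$ span an $\F_p$-space of dimension at most $Cp^{d-1}R$.

\emph{The auxiliary polynomial.} Let $v_{1,p},v_{2,p}\in\F_p((q))$ be the reductions of the entries of $\Gamma_1-\Gamma_p$ that correspond to $u_1,u_2$. Consider polynomials $\Phi\in\Z[X_0,\dots,X_{d-1},U_1,U_2]$ of degree less than $D$ in each variable.

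The values $\Phi(\bar x,v_{1,p},v_{2,p})$ lie in an $\F_p$-space of dimension at most $Cp^dD$. Taken over all admissible primes together, they admit at most
\[
\exp(CX^{d+1}D)=\exp(CD^{d+5/2})
\]
possibilities. There are at least $\exp(D^{d+3})$ polynomials with coefficients in $[0,e^D]$. So there is a nonzero $\Phi$, of height at most $e^D$, whose value is zero for every admissible $p$.

The power series $\Psi=q^{4eD}b^{2D}\Phi(x,u_1,u_2)$ is nonzero. By Proposition~\ref{prop:mult} its order is at most $D^C$, which is less than $M$. By the choice of $b$, its leading coefficient is an integer of absolute value at most $\exp(D^{1+o(1)})$. By \eqref{eq:pcurv}, this integer is divisible by every admissible prime. It is therefore at least $e^{X/2}$ in absolute value, a contradiction.
\end{proof}

\section{The Lie algebra of symmetries}\label{sec:lie}

\subsection{Prolongation}

Put $\cK_0=\cK$. Suppose that $\cK_i$ is algebraically closed, has finite transcendence degree, is stable under $\theta$ and the twists, and has $\Omega_{\cK_i}$ good. Let $\mathfrak t_i$ be the finite-dimensional space of $\C$-linear derivations $\cK_i\to\cP$ that commute with the twists. It is dual to $\Omega_{\cK_i}^0$. Let $\cK_{i+1}$ be the algebraic closure of the field generated by $\cK_i$ and the images of these derivations.

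The field $\cK_{i+1}$ has the same properties as $\cK_i$. Only goodness needs proof. The map $\delta\otimes\alpha\mapsto d(\alpha(\delta))$ is $\cK_i$-linear in $\alpha$, and it presents the relative module $\Omega_{\cK_{i+1}/\cK_i}$ as an equivariant quotient of the good module $\mathfrak t_i\otimes_\C\Omega_{\cK_i}$. So $\Omega_{\cK_{i+1}}$ is an extension of good modules.

Let $\cL=\bigcup\cK_i$, and let $\fc$ be the space of twist-invariant elements of $\Omega_\cL$. By construction,
\[
\Omega_\cL=\cL\otimes_\C\fc .
\]
So the dual space $\fm=\fc^*$ is the Lie algebra of all derivations of $\cL$ that commute with the twists, and
\[
d\omega(\delta,\delta')=-\omega([\delta,\delta'])\qquad(\omega\in\fc,\ \delta,\delta'\in\fm).
\]
By Galois descent, any twist-stable $\cL$-subspace of $\Omega_\cL$ is spanned by elements of $\fc$. In particular, the elements of $\fm$ that kill a twist-stable subfield of transcendence degree $n$ form a subalgebra of codimension $n$.

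Note that $\theta\in\fm$. Let $\fh$ be the subalgebra that kills $\cK$, and put
\[
A=\ad\theta,\qquad \fq=\fh+\C\theta .
\]
Then $\fh$ has codimension $d$, and $A\fh\subset\fh$. The operator $A$ acts on $\fm/\fh$ as a single nilpotent Jordan block, whose kernel is spanned by $\theta$. Since $\cL$ is algebraic over the field generated by the elements $\delta_1\cdots\delta_jx_i$, with $\delta_a\in\fm$, the subalgebra $\fh$ contains no nonzero ideal of $\fm$.

We shall use the realization theorem \cite{GS,Bla}. It states that a Lie algebra with a subalgebra of codimension $n$ acts transitively by formal vector fields in $n$ variables, with that subalgebra as isotropy. The kernel of the action is the largest ideal contained in the subalgebra.

\begin{lemma}\label{lem:lie}
\begin{enumerate}
\item $A$ is nilpotent and has finite rank. Moreover $\dim A\fq\le1$ and $A^2\fq=0$.
\item $\fq$ contains an abelian ideal of $\fm$ of finite codimension.
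\end{enumerate}
\end{lemma}

\begin{proof}
(1) The restrictions to $\cK$ of the products $\delta_1\cdots\delta_j$, $j\le k$, are twist-invariant and span $\cP\otimes\cD_k$. So they span $\cD_k^0$, and the entries of $N_k$ lie in $\cL$. As $N_k$ commutes with the twists, the field generated over $\cK$ by all these entries is twist-stable. Let $\fh'$ be the subalgebra that kills it. By Proposition~\ref{prop:one}, $\fh'$ has codimension at most $1$ in $\fh$.

Let $y\in\fh'$. The map $D\mapsto y\circ D$ on $\cL\otimes\cD_k$ differentiates the coefficients of $D$. It therefore commutes with $N_k$. It also preserves $\cD_k^0$, on which $N_k=\nabla$. Hence
\[
y(\theta D-D\theta)=\theta yD-yD\theta\qquad(D\in\cD_k^0),
\]
that is, $[y,\theta]D=0$. This holds for all $k$, so $[y,\theta]=0$.

Thus $A$ kills $\fh'+\C\theta$. So $A$ has finite rank, and $\dim A\fq\le1$. Up to sign, $A$ is the transpose of the locally nilpotent operator $\nabla$ on $\fc$. Having finite rank, it is nilpotent. Since $A\fq\subset\fq$, it follows that $A^2\fq=0$.

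(2) Let $\mathfrak j$ be the set of $\xi\in\fm$ for which $\ad\xi$ has finite rank. It is an ideal, and it contains $\theta$. Its centralizer $\mathfrak z$ is an ideal contained in $\ker A\subset\fq$. The ideal $[\mathfrak z,\mathfrak z]$ lies in $[\fq,\fq]\subset\fh$, so it is zero. It remains to show that $\mathfrak z$ has finite codimension.

Realize $\fm$ faithfully by formal vector fields in $d$ variables, and let $\mathcal Q$ be the fraction field of the ring of formal functions. Choose $\xi_1,\dots,\xi_n\in\mathfrak j$ forming a basis of the $\mathcal Q$-span of $\mathfrak j$. Each $\xi\in\mathfrak j$ is then $\sum\phi_i\xi_i$, with $\phi_i\in\mathcal Q$. Choose finitely many further elements of $\mathfrak j$ such that the gradients of their coefficients $\phi_i$ span the same subspace of $\mathcal Q^d$ as the gradients of all coefficients.

An element of $\fm$ that commutes with the finitely many chosen elements kills their coefficients. So it kills all the coefficients, and lies in $\mathfrak z$. Thus $\mathfrak z$ is a finite intersection of centralizers of finite codimension.
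\end{proof}

Let $\fp\supset\fh$ be any subalgebra of codimension $1$ in $\fm$, and realize $\fm$ by formal vector fields in one variable $z$. An abelian algebra of such fields has dimension at most $1$. So by Lemma~\ref{lem:lie}(2) the image is finite-dimensional. By Lie's classification we may take it to be spanned by the first one, two or three of $\partial_z,\ z\partial_z,\ z^2\partial_z$. This gives a homomorphism
\[
\pi_\fp\colon\fm\to\fsl,\qquad
\delta\mapsto\bigl(\omega_0(\delta)+\omega_1(\delta)z+\omega_2(\delta)z^2\bigr)\partial_z ,
\]
with $\ker\omega_0=\fp$. The form $\omega_0$ vanishes on $\fh$, so it lies in $\fc$. The forms $\omega_1,\omega_2$ lie in the coadjoint module that $\omega_0$ generates, so they too lie in $\fc$. They satisfy
\begin{equation}\label{eq:MC}
d\omega_0=-\omega_0\wedge\omega_1,\qquad
d\omega_1=-2\,\omega_0\wedge\omega_2,\qquad
d\omega_2=-\omega_1\wedge\omega_2 .
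\end{equation}
These are the integrability conditions of the Riccati system
\begin{equation}\label{eq:ric}
dz=\omega_0+\omega_1z+\omega_2z^2 .
\end{equation}

\subsection{The appearance of $\fsl$}

\begin{lemma}\label{lem:closed}
If $\omega\in\fc$ is closed and $\omega(\theta)=0$, then $\omega=0$.
\end{lemma}

\begin{proof}
A closed regular $1$-form on a smooth affine variety is the pullback of an invariant form on a connected commutative algebraic group \cite{FW}. (Use the universal vector extension of the semi-abelian Albanese variety, and a factor $\mathbf G_a$ for the exact part.) So $\omega=g^*\varpi$, where $G$ is such a group over $\C$, $\varpi$ is an invariant form, and $g\in G(\cL)$. After passing to a quotient, we may assume that $\varpi$ vanishes on no nontrivial connected algebraic subgroup.

For $s\in\Q$, the form $\varpi$ vanishes on the Zariski closure $Z$ of the point $T_sg-g$. So it vanishes on the subgroup generated by $Z-Z$, and $T_sg-g$ must be constant. Hence for every invariant form $\varpi'$, the series $g^*\varpi'(\theta)$ is twist-invariant, i.e., constant.

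The image of $g$ in the maximal abelian quotient of $G$ is regular at $q=0$. So these constants are zero for the forms that come from this quotient, and the image is constant. After a translation, $g$ lies in a group $\mathbf G_m^a\times\mathbf G_a^b$. Its multiplicative coordinates are then monomials in $q$, and its additive coordinates are constant. So $\omega$ is a constant multiple of $dq/q$, and the multiple is $\omega(\theta)=0$.
\end{proof}

\begin{proposition}\label{prop:sl2}
If $d\ge2$, there is a subalgebra $\fp\supset\fq$ of codimension $1$ for which $\pi_\fp$ is surjective.
\end{proposition}

\begin{proof}
Let $\fp$ be a maximal proper subalgebra containing $\fq$. Let $\fg$ be the quotient of $\fm$ by the largest ideal in $\fp$, and denote images in $\fg$ by bars. By Lemma~\ref{lem:lie}, $\fg$ is finite-dimensional. The operator $A$ acts on $\fg/\bar\fq$ as a single Jordan block.

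Suppose that $\fp$ has codimension at least $2$. Then $A$ acts nontrivially on $\fg/\bar\fp$, so $\bar\theta\neq0$. There are two cases.

First let $\fg$ have a minimal nonzero abelian ideal $V$. By maximality, $\fg=\bar\fp\ltimes V$, and $V$ is a faithful irreducible $\bar\fp$-module. So $\bar\fp$ is reductive, with center acting by scalars, and $\bar\theta$ is a nonzero nilpotent element of its semisimple part. The $A$-module $\fg/\bar\fq=\bar\fp/\bar\fq\oplus V$ is indecomposable, so $\bar\fp=\bar\fq$. The Jacobson--Morozov theorem now gives $A^2\bar\fq\neq0$, contrary to Lemma~\ref{lem:lie}.

Otherwise $\fg$ is semisimple, and $\bar\theta$ lies in a subalgebra $\mathfrak s\cong\fsl$. Write $\fg=\C[A]v+\bar\fq$. Then $A^2\fg=\C[A]A^2v$ is cyclic, so $A$ has only one Jordan block of size at least $3$. That block is $\mathfrak s$. Hence $A^3=0$ on $\fg$, and $A$ has rank at most $2+\dim A\bar\fq\le3$ there. So there is at most one block of size $2$. Such blocks occur in even number, since the degree $1$ part of $\fg$ carries a symplectic form. So there are none, and $\fg=\mathfrak s\times\fg'$.

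If $\fg'\neq0$, then $\bar\fp+\fg'=\fg$, and $\bar\fp\cap\mathfrak s$ is a nonzero ideal of $\fg$ inside $\bar\fp$. This is impossible. So $\fg=\mathfrak s$, whose maximal subalgebras have codimension $1$. This is again a contradiction.

Thus $\fp$ has codimension $1$. If the image of $\pi_\fp$ had dimension $1$, then $\omega_0$ would be closed, with $\omega_0(\theta)=0$. If it had dimension $2$, then $\omega_1$ would be closed and nonzero, with $\omega_1(\theta)=0$ because $A$ is nilpotent. Both are excluded by Lemma~\ref{lem:closed}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{An invariant curve}

A substitution $1/z=a/w+b$ in \eqref{eq:ric} replaces the first two forms by
\begin{equation}\label{eq:gauge}
a\,\omega_0\qquad\text{and}\qquad\omega_1+2b\,\omega_0+da/a .
\end{equation}

\begin{lemma}\label{lem:descent}
Let $\fp\supset\fh$ be a subalgebra of codimension $1$. By such a substitution over $\cL$, the system \eqref{eq:ric} can be changed into one whose forms $\alpha_0,\alpha_1,\alpha_2$ lie in $\Omega_\cK$. Each twist of the new system is equivalent to it over $\cK$. If $\pi_\fp$ is surjective, the system has no solution in $\mathbf P^1(\cL)$.
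\end{lemma}

\begin{proof}
Write $\omega_0=\sum w_i\,dx_i$. By \eqref{eq:MC}, the Lie derivative of $\omega_0$ along any $y\in\fh$ is a multiple of $\omega_0$. So $\fh$ kills the ratios of the $w_i$, which therefore lie in $\cK$. By \eqref{eq:gauge} we can first arrange that $\alpha_0\in\Omega_\cK$. We can then arrange that $\alpha_1$ is any chosen solution in $\Omega_\cK$ of $d\alpha_0=-\alpha_0\wedge\alpha_1$.

The second equation of \eqref{eq:MC} now gives $\alpha_2=\beta+u\alpha_0$, with $\beta\in\Omega_\cK$ and $u\in\cL$. The third gives $du\wedge\alpha_0\in\cL\otimes\bigwedge^2\Omega_\cK$. Hence $u\in\cK$.

The original system is twist-invariant. So the new one is related to each of its twists by a substitution over $\cL$, and \eqref{eq:gauge} shows that $a,b\in\cK$.

Finally, let $\pi_\fp$ be surjective, and let $z\in\mathbf P^1(\cL)$ solve \eqref{eq:ric}. The element $\pi_\fp(\theta)$ is nilpotent. So after a constant M\"obius transformation, contraction with $\theta$ shows that $\theta z$ is constant. For a Puiseux series this forces $z$ to be constant. But then \eqref{eq:ric} is a linear relation among $\omega_0,\omega_1,\omega_2$, contrary to surjectivity.
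\end{proof}

We use the following theorem of Loray, Pereira and Touzet \cite[Thm.~E]{LPT}, which builds on that of Corlette and Simpson \cite{CS}. For an integrable Riccati system with rational coefficients on a projective manifold, at least one of the following holds.
\begin{enumerate}
\item[(i)] On a generically finite cover, it is birationally equivalent to $dz=\omega z$ or $dz=\omega$, with $\omega$ closed.
\item[(ii)] It is birationally equivalent to the pullback of a system on a curve.
\item[(iii)] It has regular singularities and Zariski dense monodromy $\rho$, and $\rho$ factors, by a rational map, through a tautological representation of a polydisk Shimura orbifold.
\end{enumerate}
In case (iii), the coordinates of the polydisk give multivalued holomorphic functions $\tau_1,\dots,\tau_g$, with values in $\HH$, on a Zariski open set. Their monodromies $\rho_1,\dots,\rho_g$ are Galois conjugates of $\rho$. The level sets of $\tau_i$ form an algebraic foliation $\cF_i$. It is defined by the first form of a rational Riccati system with monodromy $\rho_i$.

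The function $\tau_i$ gives the Hodge filtration of a polarized variation of Hodge structure on the irreducible local system $\operatorname{Ad}\rho_i$. Such a structure is unique up to a shift \cite[Prop.~1.13]{Del}. Therefore
\begin{equation}\label{eq:hodge}
\text{$\rho_i$ determines $\tau_i$ up to a M\"obius transformation.}
\end{equation}
This remains true after pullback by any dominant morphism.

\begin{proposition}\label{prop:curve}
There is a nonconstant $t\in\cK$ such that $\overline{\C(t)}$ is stable under the twists.
\end{proposition}

\begin{proof}
If $d=1$, take $t=f$. Let $d\ge2$, and suppose that there is no such $t$. Take $\fp$ as in Proposition~\ref{prop:sl2}. Regard the system of Lemma~\ref{lem:descent} as defined on a projective manifold whose function field has algebraic closure $\cK$. It has no solution in $\mathbf P^1(\cK)$, so case (i) does not occur.

In case (ii), the system is equivalent over $\cK$ to one defined over some $\overline{\C(t)}$. It is then also equivalent to one defined over $\overline{\C(t')}$, where $t'=T_st$. We can choose $s$ so that $t,t'$ are algebraically independent. Restrict the system to a general curve on which $t'$ is constant and $t$ is not. There it is trivial. So the system over $\overline{\C(t)}$ has an algebraic solution, a contradiction.

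There remains case (iii). A twist is represented by two dominant maps $p_1,p_2$ from a third variety, and $p_1^*\rho\cong p_2^*\rho$ by Lemma~\ref{lem:descent}. By Galois conjugation, $p_1^*\rho_i\cong p_2^*\rho_i$. By \eqref{eq:hodge}, each foliation $\cF_i$ is twist-invariant.

It follows that $\cF_i$ has no nonconstant first integral in $\cK$, since such an integral could serve as $t$. It also follows that $\cF_i$ is defined by an element of $\fc$. The kernel of this element is a subalgebra $\fp_i\supset\fh$ of codimension $1$.

We now have two Riccati systems over $\cK$ whose first forms define $\cF_i$. One comes from $\tau_i$, and the other from $\fp_i$. We claim that they are equivalent. By \eqref{eq:gauge} we may suppose that they have the same $\alpha_0,\alpha_1$. Their third forms then differ by $u\alpha_0$, for some $u\in\cK$.

If $u\neq0$, then \eqref{eq:MC} shows that $\sqrt u\,\alpha_0$ is closed. So the first system can be normalized to have $d\alpha_0=0$ and $\alpha_1=0$. Then $\alpha_2=v\alpha_0$, where $v$ is a first integral, hence a constant. The system then has a constant solution, contrary to the Zariski density of $\rho_i$. The claim follows. In particular each $\pi_{\fp_i}$ is surjective.

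If $\pi_{\fp_i}$ and $\pi_{\fp_j}$ had different kernels, $\fm$ would map onto $\fsl\times\fsl$. Then $\fm/\fh$ would map $A$-equivariantly onto
\[
\fsl/\pi_{\fp_i}(\fh)\ \oplus\ \fsl/\pi_{\fp_j}(\fh).
\]
Both summands are nonzero, so this is impossible for a single Jordan block.

The homomorphisms $\pi_{\fp_i}$ thus differ by inner automorphisms of $\fsl$, and their Riccati systems are equivalent over $\cL$. By \eqref{eq:hodge}, the $\tau_i$ are M\"obius transforms of one another. So the image in the Shimura orbifold is a curve, and $\cF_1$ has a nonconstant rational first integral. This is a contradiction.
\end{proof}

\subsection{A Schwarzian equation}

Fix $t$ as in Proposition~\ref{prop:curve}, and put $t_n=\theta^nt$.

\begin{lemma}\label{lem:schwarz}
The series $\sigma=t_3/t_1^3-\frac32\,t_2^2/t_1^4$ is algebraic over $\C(t)$. Hence $d\le3$.
\end{lemma}

\begin{proof}
The form $dt/t_1$ is unchanged when $t$ is replaced by a nonconstant element of $\overline{\C(t)}$. So it lies in $\fc$. For $\delta\in\fm$ put
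\[
c_k(\delta)=\frac{((-A)^k\delta)\,t}{t_1}\in\C,\qquad v_\delta(z)=\sum_kc_k(\delta)\frac{z^k}{k!}.
\]
The $v_\delta$ are polynomials of bounded degree, since $A$ is nilpotent. From $\delta\theta=\theta\delta-A\delta$ one obtains
\begin{equation}\label{eq:jets}
\delta t_n=\sum_k\binom nk c_k(\delta)\,t_{n-k+1}.
\end{equation}
In particular $c_0([\delta,\delta'])=c_0(\delta')c_1(\delta)-c_0(\delta)c_1(\delta')$. Applying powers of the derivation $-A$ gives
\[
v_{[\delta,\delta']}=v_{\delta'}\frac{dv_\delta}{dz}-v_\delta\frac{dv_{\delta'}}{dz}.
\]
The space of the $v_\delta$ is stable under $d/dz$, so it consists of all polynomials of degree at most some $n$. Closure under this bracket forces $n\le2$.

Now \eqref{eq:jets} shows that $\delta\sigma=0$ whenever $c_0(\delta)=0$. So $d\sigma$ is a multiple of $dt$, and $\sigma\in\overline{\C(t)}$. Thus $\C\langle t\rangle$ has transcendence degree at most $3$. By Lemma~\ref{lem:simple}, its algebraic closure is $\cK$.
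\end{proof}

\subsection{Arithmeticity}

The series $f$ converges on $|q|<1$ and is not rational. By the P\'olya--Carlson theorem \cite{Car}, the unit circle is its natural boundary. So $f$ is holomorphic on $\HH$ and continues across no real point.

Let $X$ be the smooth projective curve with function field $\C(t,\sigma)$. Let $X^0$ be a hyperbolic Zariski open subset on which $t$ is a local coordinate and $\sigma$ is regular. The series $t,\sigma$ are algebraic over the field of meromorphic functions on $\HH$. So they converge for large $\Im\tau$ and define a germ $g_0\colon\tau\mapsto(t,\sigma)\in X^0$. This germ continues along every path in $\HH$ that avoids a certain discrete set, with values in $X^0$ and with finitely many branches.

By the definition of $\sigma$, the inverse of $g_0$ satisfies the Schwarzian equation $\{\tau,t\}=-\sigma$. It therefore extends to a locally biholomorphic developing map
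\[
\mathrm{dev}\colon\widetilde{X^0}\to\mathbf P^1(\C),
\]
with monodromy group $\Gamma\subset PSL(2,\C)$. The image of $\mathrm{dev}$ contains all of $\HH$ except for a discrete set.

\emph{The image lies in $\HH$.} Otherwise, follow a path from the base point until its image first meets the boundary of $\HH$. The local inverse of $\mathrm{dev}$ there continues $t$ holomorphically across a real interval. But $f$ is algebraic over $\C\langle t\rangle$, by Lemma~\ref{lem:simple}, and this relation persists along the path. So $f$ continues across some point of the interval, which is impossible. It follows that $\Gamma\subset PSL(2,\R)$.

\emph{The group $\Gamma$ is a lattice.} Near a general point of $\HH$, the local inverses of $\mathrm{dev}$, projected to $X^0$, are branches of $g_0$. So they are finite in number. If $g$ is one of them and $\gamma\in\Gamma$ is near the identity, then $g\circ\gamma$ is also one of them, and distinct $\gamma$ give distinct germs. So $\Gamma$ is discrete. The induced map $X^0\to\Gamma\backslash\HH$ has an image of full measure, and by the Schwarz lemma it does not increase hyperbolic area. So $\Gamma\backslash\HH$ has finite area.

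By the big Picard theorem, this map extends to the compactified curves. So there is a nonconstant $\Gamma$-automorphic function $J$, meromorphic at the cusps, with $J\in\C(t,\sigma)$. Its stabilizer $\Gamma'$ in $PSL(2,\R)$ is discrete and contains $\Gamma$, so it is a lattice. As $J$ is a Puiseux series in $q$, the group $\Gamma'$ contains a nonzero integer translation.

\emph{The group $\Gamma'$ is arithmetic.} For $s\in\Q$, the function $J(\tau+s)$ is algebraic over $\C(J)$, by Proposition~\ref{prop:curve}. So it is fixed by a subgroup of finite index in $\Gamma'$. Hence every rational translation commensurates $\Gamma'$, and the commensurator is not discrete. By Margulis's theorem \cite[Ch.~IX]{Mar}, a lattice whose commensurator is not discrete is arithmetic.

Since $\Gamma'$ has a cusp at $\infty$, it is conjugate to a group commensurable with $\Gamma(1)$ by a map $\tau\mapsto a\tau+b$. Comparing translations shows that $a\in\Q$, so we may take $a=1$. Thus
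\[
j(\tau+b)\in\cK\qquad\text{for some }b\in\R .
\]

Complex conjugation of coefficients preserves $\cK$, because $f$ has real coefficients. So $j(\tau-b)\in\cK$ as well. By a theorem of Pila \cite{Pila}, if $\tau_1,\tau_2$ are nonconstant algebraic functions of $\tau$ that are not related by an element of $GL^+(2,\Q)$, then the six functions $j(\tau_i),j'(\tau_i),j''(\tau_i)$ are algebraically independent. As $d\le3$, this forces $b\in\Q$. Applying the twist $T_{-b}$ gives $j(\tau)\in\cK$.

Hence $\cK$ contains $\C(j,\theta j,\theta^2j)=\cM$, which has transcendence degree $3$. So $d=3$ and $\cK=\overline{\cM}$. All the series involved have rational coefficients, so the algebraic relations are defined over $\Q$. This completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Discussion}\label{sec:discussion}

Within the class of maximally unipotent equations, Theorem~\ref{thm:main} explains why no second example for Nesterenko's method has been found. Any candidate with integer coefficients of slow growth generates, up to algebraic closure, the field that Nesterenko already treated. Orders $2$ and greater than $3$ cannot occur for the minimal equation.

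The local hypothesis cannot simply be deleted. The series $E_4+q$ satisfies an autonomous equation of order $4$, and it is not algebraic over $\cM$. The natural conjecture is that every differentially algebraic series of slow growth is algebraic over $\Q(q,E_2,E_4,E_6)$. We have not proved this. Nor have we treated the wider setting of \cite{Fon}, which allows meromorphic solutions and number fields.

Proposition~\ref{prop:twist} needs only a Fuchsian linearization, and Lemma~\ref{lem:small} needs only that the module be good. The single Jordan block is used in \S\ref{sec:sieve}, where it makes $Z_p$ a curve, and in \S\S\ref{sec:lie}--\ref{sec:proof}, where it leaves room for only one copy of $\fsl$. With several blocks, one would have to rule out transcendental curves on Hilbert and Siegel modular varieties, and also equations whose local monodromy is trivial.

\section*{Appendix: A multiplicity estimate}
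\renewcommand{\thesection}{A}
\setcounter{theorem}{0}

The estimate below is of the type proved by Nesterenko \cite{Nes} and Binyamini \cite{Bin} under the so-called $D$-property. We need no sharp exponent, but we do need uniformity in a twist, so we give a direct proof.

Call a power series \emph{tame} if it lies in a finitely generated $\theta$-stable subalgebra of $\C[[q]]$ that contains $q$. Generators $q,y_1,\dots,y_n$ of such an algebra satisfy a polynomial system $\theta y=V(q,y)$. Call a Laurent series tame if it is a power of $q$ times a tame power series.

Since $V(0,y(0))=0$, the substitution $y=y(0)+qy^*$ gives another polynomial system,
\[
\theta y^*=q^{-1}V\bigl(q,\,y(0)+qy^*\bigr)-y^* .
\]
We call this a \emph{shift}. It lowers by $1$ each eigenvalue of $\partial V/\partial y$ at the initial point.

\begin{lemma}\label{lem:tame}
The tame Laurent series form a field. If $z\in\C((q))$ satisfies $P(z,\theta z,\dots,\theta^nz)=0$, where $P$ has tame coefficients and its linearization at $z$ has order $n$ and is Fuchsian, then $z$ is tame.
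\end{lemma}

\begin{proof}
A shift shows that if $u$ is a tame power series with $u(0)=0$, then $u/q$ is a tame power series. If $u(0)\ne0$, then $1/u$ is tame, since $\theta(1/u)=-\theta u/u^2$. So the tame series form a field.

Let $P_i$ be the coefficients of the linearization. The Fuchs condition is $\ord P_i\ge\ord P_n$. Write $z=z_0+q^ew$, where $e$ is large, $z_0$ is a Laurent polynomial, and $w\in\C[[q]]$. Divide the equation by $q^{e+\ord P_n}$. The result is an equation for $w$ whose coefficients are tame power series, and whose derivative with respect to $\theta^nw$ takes a value $u$ with $u(0)\neq0$. Differentiating this equation shows that adjoining $w,\dots,\theta^nw$ and $1/u$ to the coefficient algebra gives a $\theta$-stable algebra.
\end{proof}

\begin{proposition}\label{prop:mult}
Let $y_1,\dots,y_n$ be tame. There is a constant $C$ such that, for every $c\in\C^\times$ and $D\ge2$, each polynomial of degree at most $D$ in $q$, the $y_i(q)$ and the $y_i(cq)$ either is zero or has order at most $D^C$.
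\end{proposition}

\begin{proof}
We may assume that the $y_i$ are power series satisfying a polynomial system. After finitely many shifts and a translation, we may also assume that $y(0)=0$ and that all eigenvalues of $\partial V/\partial y$ at the origin have negative real part. The pair $(y(q),y(cq))$ satisfies a system with the same properties, whose degree and dimension do not depend on $c$. So it suffices to bound the order of $\Phi(q,y(q))\neq0$ by $D^C$, where $\deg\Phi\le D$ and $C$ depends only on $n$ and $\deg V$.

Put $\Xi=q\partial_q+\sum V_i\partial_{y_i}$. By Gabrielov's theorem \cite{Gab}, the multiplicity of $\Phi$ on a trajectory through a nonsingular point of $\Xi$ is either infinite or at most $K=D^C$. Hence the zero set of the ideal
\[
I=(\Phi,\ \Xi\Phi,\ \dots,\ \Xi^K\Phi)
\]
is invariant under the flow, and $J=\sqrt I$ is stable under $\Xi$.

Let $\hat J$ be the ideal that $J$ generates in $\C[[q,y]]$. The operator $\Xi$ acts on the quotient by each power of the maximal ideal. Its spectral projections on these quotients are compatible, and they preserve the closed ideal $\hat J$. Let $m=\ord\Phi(q,y(q))$, and let $\Psi\in\hat J$ be the projection of $\Phi$ for the eigenvalue $m$. Then $\Psi(q,y(q))$ is a nonzero multiple of $q^m$.

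On $\C[[q,y]]/(q^m)$, all eigenvalues of $\Xi$ have real part less than $m$. So $\Psi$ is divisible by $q^m$, and the quotient is a unit. Thus $q^m\in\hat J$. Since $J$ is radical, there is a polynomial $u$ with $u(0)\neq0$ and $qu\in J$.

By Koll\'ar's effective Nullstellensatz \cite{Kol}, an ideal generated in degree at most $R\ge3$, in $n+1$ variables, contains the $R^{n+1}$th power of each element of its radical. So $(qu)^E\in I$ for some $E\le D^C$. Every element of $I$ vanishes on the curve $y=y(q)$ to order at least $m$. Hence $m\le E$.
\end{proof}

\end{document}
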